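# The susceptibility matrix and the lowest energy levels of the quantum SK model, including the spin glass susceptibility of the ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random phase approximation gives the ground-state susceptibility matrix of the transverse-field Sherrington-Kirkpatrick model, in operator norm, up to the critical coupling. This yields Young's formula for the spin glass susceptibility and the limiting value of the gap. In a strong field we also show that the gap has Tracy-Widom fluctuations.

## I. Introduction

We consider the quantum Sherrington-Kirkpatrick (SK) model

$$\mathcal H=-\frac J2\sum_{i,j=1}^NW_{ij}\sigma_i^z\sigma_j^z-\Gamma\sum_i\sigma_i^x .\tag{1}$$

Here $W$ is a symmetric Gaussian (GOE) matrix with variances $(1+\delta_{ij})/N$ and eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. Its diagonal only adds a constant.

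Young [1] calculated the spin glass susceptibility with replicas. In the paramagnetic phase he found $\chi_{SG}=\chi^0/(1-J^2\chi^0)$, where $\chi^0$ is the squared local susceptibility of a self-consistent one-spin problem [2, 3]. He remarked that this resembles the random phase approximation (RPA). We shall prove that the RPA holds for the whole susceptibility matrix of a typical sample.

Rigorous results include variational formulas for the free energy [4], the regime $\beta J<1$ [5], glass order at low temperature and weak field [6], and the phase boundary of a modified model [7]. The closest work is that of Manai and Warzel [8], who bound the susceptibility matrix for $\Gamma>4J\tanh\beta\Gamma$; see also Ref. [9]. Numerically, the zero-temperature transition is near $\Gamma=1.5J$ [10]. For the classical model at high temperature, resolvent formulas for the correlation matrix are known [11]. Studies of small systems suggested that the quantum gap might not be self-averaging [12].

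Let $\Omega$ be the ground state and $\omega_1\le\omega_2\le\cdots$ the excitation energies. We set $T=0$ *before* letting $N\to\infty$, and define

$$\chi_{ij}(z)=\sum_{k\ge1}\frac{2\omega_k\langle\Omega|\sigma_i^z|k\rangle\langle k|\sigma_j^z|\Omega\rangle}{\omega_k^2-z^2},\qquad\chi_{SG}=\frac1N\operatorname{tr}\chi(0)^2 .\tag{2}$$

Let $r(t)$ be the smallest solution of the one-spin equation (6) at $T=0$, and put

$$\hat r(z)=\int r(t)\cosh(zt)\,dt,\qquad\Sigma=\frac1{\hat r}+J^2\hat r,\qquad J_c=\sup\{J:J\hat r(0)<1\}.\tag{3}$$

Thus $J_c$ is the critical coupling of the replica theory. For every $0<J<J_c$ there is a unique $\Delta>0$ with $J\hat r(\Delta)=1$, and we prove the following, with limits taken in probability.

- At frequencies below $\Delta$, the matrix $\chi(z)$ is within $N^{-1/2+\varepsilon}$ of $(\Sigma(z)-JW)^{-1}$ in operator norm, Eq. (32).
- Young's formula holds in the ground state, at all such frequencies, Eq. (33).
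- The gap $\omega_1$ converges to $\Delta$, Eq. (34).
- The largest eigenvalues of $\chi(z)$ follow those of $W$ up to $o(N^{-2/3})$, Eq. (36).
- If $J\le\Gamma/40$, the same is true of the many-body levels $\omega_k$, so the gap has Tracy-Widom fluctuations, Eq. (40).

Sections II–IV construct an expansion in $1/N$ that remains valid at $\beta\sim\log N$, and Secs. V–VII apply it. Using such an expansion to exclude stray eigenvalues is in the spirit of Ref. [13].

We write $\mathbb E$ for the disorder average, $\|\cdot\|$ for the operator norm and $|\cdot|_2$ for the Hilbert-Schmidt norm. The letter $c$ denotes positive constants, and "w.h.p." means with probability tending to one.

## II. The one-spin problem

### A. Correlation inequalities

A path $S(t)=\pm1$ lives on the circle $[-\beta/2,\beta/2]$, and $|t|$ is the distance from $0$. Let $\mu$ be the path measure of a free spin, which flips at rate $\Gamma$, and let $(\cdot,\cdot)$ be the $L^2$ product. Tilting $\mu$ by $\exp[\frac12(S,KS)+(x,S)]$ gives a measure with mean $m_K(x)$ and covariance $C_K(x)$. We write $C_K=C_K(0)$. For $\beta=\infty$ we take the increasing limit of intervals with free ends.

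If $K\ge0$ pointwise, this measure is a limit of Ising ferromagnets, so the following inequalities hold.

(a) $C_K$ increases with $K$ and with the volume (Griffiths).

(b) $0\le C_K(x)\le C_K$ pointwise for every real field $x$. These are the FKG and Ding-Song-Sun [14] inequalities. The latter was applied to a quantum spin in Ref. [8].

(c) In zero field, let $M(s,t;u,v)$ be the covariance of $S(s)S(t)$ and $S(u)S(v)$. Then (Griffiths, Lebowitz [15])

$$0\le M\le M_0:=C_K(s,u)C_K(t,v)+C_K(s,v)C_K(t,u).\tag{4}$$

(d) In zero field, the cumulants obey $(-1)^{k-1}u_{2k}\ge0$ (Shlosman [16]).

(e) In a zero-field ferromagnet with correlations $C$, keep some of the bonds and call the new correlations $C'$. Then

$$C(o,t)\le C'(o,t)+\sum_{\text{removed }(u,v)}C'(o,u)\tanh(K_{uv})\,C(v,t),\tag{5}$$

where both orientations of each removed bond are included.

This form of the Simon-Lieb inequality [17] follows from the switching lemma. Superpose a current with sources $o,t$ and a sourceless current on the kept bonds. Through kept bonds, $o$ is joined either to $t$ or to an end $u$ of a removed bond with odd current. Making that current even costs $\tanh K_{uv}$, and switching then gives Eq. (5).

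The self-consistent equation is

$$r_\beta=C_{J^2r_\beta}.\tag{6}$$

By (a), iteration from zero increases to the smallest nonnegative solution. This solution is even, translation invariant and increasing in $J$. We put $r=r_\infty$.

Since $r_\beta\ge e^{-2\Gamma|t|}$, the function $r_\beta$ is $2\Gamma$-Lipschitz and $J_c\le\Gamma$. Keeping only the nearest-neighbor bonds in Eq. (5) gives $\int C_K\le1/(\Gamma-\int K)$, whence $J_c\ge\Gamma/2$.

### B. Decay of the correlation function

For even kernels, scalar or matrix valued, put $\|f\|_\gamma=\int\|f(t)\|\cosh(\gamma t)\,dt$. This norm is submultiplicative under convolution. Also, $|f|\le e^{-\gamma|t|}$ implies $|f*g|\le2\|g\|_\gamma e^{-\gamma|t|}$.

Take $\beta,\beta'\in[4\ell,\infty]$ and set

$$\rho=r_\beta1_{|t|\le\ell},\qquad b=\rho(\ell)(\delta_\ell+\delta_{-\ell})+J^2(\rho*\rho)1_{|t|>\ell}.$$

Let $g\ge0$ be a bounded even kernel on the circle $\beta'$, and let $e=(g-\rho)_+$. Apply Eq. (5), keeping the chain on $[-\ell,\ell]$ and the kernel $J^2\min(g,\rho)$ inside it. By (a) we have $C'(0,u)\le\rho(u)$, so

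$$C_{J^2g}\le\rho+(b+J^2\rho*e)*C_{J^2g}.\tag{7}$$

Suppose that $J\|\rho\|_\gamma\le\theta<1$, $\|b\|_\gamma\le\varepsilon$ and $J\|e\|_\gamma\le\sqrt\varepsilon$. For small $\varepsilon$, iterating Eq. (7) gives

$$J\|(C_{J^2g}-\rho)_+\|_\gamma\le\theta\,\frac{\varepsilon+\theta\sqrt\varepsilon}{1-\varepsilon-\theta\sqrt\varepsilon}\le\theta\sqrt\varepsilon .$$

Induction over the iterates of Eq. (6) therefore yields

$$J\|(r_{\beta'}-\rho)_+\|_\gamma\le\sqrt\varepsilon,\qquad r_{\beta'}(t)\le4e^{\gamma\ell}e^{-\gamma|t|}.\tag{8}$$

We use this in three ways.

- **$\beta=\beta'=\infty$.** If $J\hat r(\gamma)<1$, then $\|b\|_\gamma\to0$ along a sequence of $\ell$. For such an $\ell$ the induction survives a small increase of $\gamma$, or of $J$ because of the spare factor $\theta$. So the condition $J\hat r(\gamma)<1$ is open in both variables. Since $\hat r$ is increasing and left-continuous in both, $J\hat r(\Delta)=1$ for some $\Delta\in(0,2\Gamma)$. Likewise $J\hat r(0)\to1$, and hence $\Delta\to0$, as $J\uparrow J_c$.
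- **$\beta=\infty$, $\beta'$ large.** Equation (8) gives bounds uniform in $\beta'$ for each $\gamma<\Delta$.
- **One circle finite, with $\ell$ a quarter of its length.** The preceding bounds, at a slightly larger $\gamma$, make $\|b\|_\gamma$ exponentially small. We apply Eq. (8) with the two circles in either order.

Hence, for each $\gamma<\Delta$ and all $\beta$ above some $\beta_0$,

$$\boxed{J\|r_\beta\|_\gamma\le\theta<1,\qquad r_\beta(t)=O(e^{-\gamma|t|}),\qquad\|r_\beta-r\|_\gamma=O(e^{-c\beta}).}\tag{9}$$

From here until Sec. VI C we fix $\gamma\in(0,\Delta)$, write $r$ for $r_\beta$, and put $\bar\chi=\int r$. We denote by $\nu$ the zero-field measure with kernel $J^2r$. The first two bounds in Eq. (9) persist when $J$ is decreased, so the estimates of Secs. II C–IV are uniform over all smaller couplings.

### C. Decay of the cumulants

For a set $A$ of an even number of times, define $w(A)=\int_0^{\beta/2}n_A(y)\,dy$. Here $n_A(y)=0$ if all the $|t_i|$ are on one side of $y$. Otherwise $n_A(y)$ is $1$ or $2$, according as an odd or even number of them lie below $y$.

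The function $w$ is 1-Lipschitz in each time and is at least $\max|t_i|-\min|t_i|$. Checking each $y$ separately shows that, for sets $A_1,A_2$ of odd size,

$$w(A_1\cup A_2)\le w(A_1,t)+w(A_2,t),\qquad w(A)\le w(A,t,t).\tag{10}$$

We call $\sup|f|e^{\gamma w}$ the *block norm* of $f$, and now bound it for the cumulants of $\nu$.

First take the free spin. Order the $|t_i|$ together with $0$ and $\beta/2$, and let $d_0,\dots,d_{2k}$ be their spacings. The spins at the times $\pm|t_i|$, $0$ and $\beta/2$ form an Ising ring, in which each $x_j=e^{-2\Gamma d_j}$ is the hyperbolic tangent of two couplings. Thus $u_{2k}$ is one of finitely many polynomials in the $x_j$, divided by $(1+\prod x_j^2)^k$.

For $0<j<2k$, the cumulant vanishes at $x_j=0$, by independence. It is multiplied by $(-1)^j$ under $x_j\to-x_j$, as one sees by flipping the spins on one side. So the polynomial is divisible by $x_j$ for odd $j$ and by $x_j^2$ for even $j$. This gives $|u_{2k}|=O(e^{-2\Gamma w})$.

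Now turn on the kernel $\lambda J^2r$, with $0\le\lambda\le1$. Then

$$\partial_\lambda u(A)=\frac{J^2}2\iint r(s-t)\Big[u(A,s,t)+\sum_{A=A_1\sqcup A_2}u(A_1,s)\,u(A_2,t)\Big]ds\,dt .$$

By (d), the first term decreases $|u(A)|$ and can be dropped.

Let $y_k$ be the block norm of $u_{2k}$. We have $y_1=O(1)$ because $u_2\le r$. For $k\ge2$, the terms in which $A_1$ or $A_2$ is a single time have block norm $O(y_k)$, by Eq. (9). The others are $O(\beta y_iy_j)$ with $i,j<k$, by Eq. (10). Gronwall's inequality and induction give

$$\boxed{|u_{2k}(A)|\le\beta^{O(1)}e^{-\gamma w(A)}.}\tag{11}$$

## III. The replica symmetric saddle point

We must show that this one-spin solution dominates all other saddle points, including those that are neither positive nor translation invariant.

### A. A bound on the covariance

Let $\mathcal I$ be the set of symmetric kernels with $0\le D\le r$ pointwise. If $D\in\mathcal I$, then (a) and (b) give $C_{J^2D}(x)\in\mathcal I$ for all $x$. In particular $m_{J^2D}$ is $\bar\chi$-Lipschitz.

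We claim that, for any random field $x$,

$$G=\mathbb E_xC_{J^2G}(x)\ \text{ and }\ J\|G\|\le1\quad\Longrightarrow\quad G\in\mathcal I.\tag{12}$$

Suppose that $G=D+A$ with $D\in\mathcal I$ and $A$ positive semidefinite of finite trace. This is true with $D=0$.

Given $x$, draw $S$ from the measure with kernel $J^2G$. Put $\phi=J^2AS+JA^{1/2}\eta$, with $\eta$ white noise. Conditionally on $\phi$, the path has kernel $J^2D$ and field $x+\phi$. Writing $m=m_{J^2D}$, we obtain $G=D'+A'$, where

$$D'=\mathbb E\,C_{J^2D}(x+\phi)\in\mathcal I,\qquad A'=\mathbb E\operatorname{Cov}\big(m(x+\phi)\,\big|\,x\big).$$

The new $A'$ is again positive semidefinite.

Let $S'$ be a conditionally independent copy of $S$, and form $\phi'$ with the same $\eta$. Then $A'=\mathbb E\,U\otimes U'$, where

$$\sqrt2\,U=m(x+\phi)-m(x+\phi'),\qquad\sqrt2\,U'=S-S'.$$

We have $\mathbb E\,U'\otimes U'=G$ and $\|U\|\le\bar\chi J^2\|AU'\|$. Hence

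$$|A'|_2^2\le\|G\|\,\mathbb E\|U\|^2\le\bar\chi^2J^4\|G\|^2|A|_2^2\le\theta^2|A|_2^2 .$$

Repeating this step proves Eq. (12), since $\mathcal I$ is closed.

### B. The global maximum

For positive semidefinite $Q,q$ of trace at most $\beta$, let $x$ be Gaussian with covariance $J^2q$, and define

$$\Psi(Q,q)=\mathbb E_x\log\int e^{\frac{J^2}2(S,(Q-q)S)+(x,S)}d\mu-\frac{J^2}4\big(|Q|_2^2-|q|_2^2\big).\tag{13}$$

Put $T_1=\mathbb E_x\langle S\otimes S\rangle$ and $T_2=\mathbb E_x\langle S\rangle\otimes\langle S\rangle$. Gaussian integration by parts gives

$$\partial_Q\Psi=\tfrac12J^2(T_1-Q),\qquad\partial_q\Psi=\tfrac12J^2(q-T_2).\tag{14}$$

Write $y=(Q,q)$, $y_*=(r,0)$, $T=(T_1,T_2)$ and $p=\Psi(y_*)$. We shall show that

$$\boxed{\inf_q\Psi(Q_0,q)\le p-cJ^2\delta^2\quad\text{if }|Q_0-r|_2\ge\delta\text{ and }\delta\le c\beta^{-3}.}\tag{15}$$

**Near $y_*$.** The derivative of $T$ at $y_*$ is $(\dot Q,\dot q)\mapsto(\frac12J^2M\dot Q,\ J^2r\dot qr)$. By Eq. (4) and the Schur test its norm is at most $\theta^2$. Along segments, $T$ has first derivatives $O(\beta^2)$ and second derivatives $O(\beta^3)$. Therefore

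$$|T(y)-y|_2\ge c|y-y_*|_2\quad\text{for }|y-y_*|_2\le c\beta^{-3}.\tag{16}$$

**Fixed points.** Add to $x$ an independent Gaussian field of covariance $\varepsilon J^2v$, where $v=C_0$ is strictly positive definite. At fixed $\beta$, the resulting $\Psi^\varepsilon$ and $T^\varepsilon$ differ from $\Psi$ and $T$ by $O(\varepsilon)$.

Their one-spin weights have bounded mean square relative to $\mu$. So the kernels $T^\varepsilon$ are equi-Lipschitz, and lie in a compact convex set.

At a fixed point of $T^\varepsilon$, the kernel $G=Q-q$ satisfies $G=\mathbb E_xC_{J^2G}(x)$. Let $Ge=ge$. Integration by parts gives $\mathbb E[(e,\langle S\rangle)(e,x)]=g\,\mathbb E(e,x)^2$. By Cauchy-Schwarz,

$$(e,qe)\ge J^2g^2\,(e,(q+\varepsilon v)e).$$

Thus $Jg<1$, and Eq. (12) gives $G\in\mathcal I$.

The Lipschitz bound on $m_{J^2G}$ now gives $\operatorname{tr}q\le\theta^2\operatorname{tr}(q+\varepsilon v)$. As $\varepsilon\to0$, any limit of fixed points therefore has $q=0$ and $G=C_{J^2G}\in\mathcal I$. Minimality of $r$ forces $G=r$. So all fixed points tend to $y_*$.

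**A path to a fixed point.** Consider the equations

$$Q(u)=e^{-u}Q_0+\int_0^ue^{u'-u}\,T_1^\varepsilon(y(u'))\,du',\qquad q(u)=\int_u^\infty e^{u-u'}\,T_2^\varepsilon(y(u'))\,du'.$$

The right sides are continuous in the locally uniform topology, and they produce equi-Lipschitz paths in a compact convex set. By the Schauder-Tychonoff theorem there is a solution.

By Eq. (14) it is a gradient ascent, with $\partial_u\Psi^\varepsilon=\frac12J^2|\dot y|_2^2$ and $|\dot y|_2=|T^\varepsilon(y)-y|_2$. Since $\Psi^\varepsilon$ is bounded, the path accumulates at a fixed point. For small $\varepsilon$ it must therefore cross the shell $\delta/2\le|y-y_*|_2\le\delta$. By Eq. (16) it gains at least $cJ^2\delta^2$ there. Letting $\varepsilon\to0$ proves Eq. (15).

### C. The overlaps

The Gibbs measure of the $N$ paths has weight $e^{\frac J2(S,WS)}\mu^{\otimes N}$, with total mass $Z$. Equivalently, it is proportional to

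$$e^{\frac12(S,VS)}\nu^{\otimes N},\qquad V=JW-J^2r .$$

For replicas $a,b$ let

$$R_{ab}(s,t)=\frac1N\sum_iS_i^a(s)S_i^b(t),\qquad X_{ab}=R_{ab}-\delta_{ab}r .$$

Take $\beta_0\le\beta\le\log^2N$ and $\alpha=1/300$. We claim that, outside a disorder event of probability $e^{-\sqrt N}$,

$$\boxed{\big\langle1\{|X_{ab}(s,t)|>N^{-\alpha}\}\big\rangle\le e^{-N^{2/3}}\quad\text{for all }a,b,s,t.}\tag{17}$$

If $J\le N^{-1/100}$ and $\|W\|\le3$, the density relative to $\nu^{\otimes N}$ is $e^{O(\beta N^{0.99})}$, and Hoeffding's inequality suffices. We may therefore assume $J>N^{-1/100}$.

**Discretization.** Divide the circle into $\lceil N^{1/4}\rceil$ cells of length $h$. Call a configuration *regular* if at most $3N\Gamma h$ spins flip in each cell.

Weighting the flips in one cell by the factor $e$ changes $\Gamma$ to $e\Gamma$ there. Hölder's inequality for traces bounds the resulting Gibbs expectation by $e^{(e-1)N\Gamma h}$. So irregular configurations have probability at most $e^{-cN^{3/4}}$. The same holds under $\nu^{\otimes N}$, where each spin flips in a cell with probability at most $\Gamma h$.

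We classify regular configurations, or pairs of them, by the values of $R_{11}$, or $R_{12}$, on the grid. There are $e^{O(\sqrt N\log N)}$ classes. Within a class the overlap varies by $O(\beta h)$ in $|\cdot|_2$.

**Upper bound.** Let $Q$ be a self-overlap in a given class. We use Guerra's interpolation [18] between $\frac J2(S,WS)$ and $N$ copies of the exponent in Eq. (13). The derivative of $\mathbb E\log Z_{\rm class}$ is

$$\tfrac14NJ^2\,\mathbb E\big\langle|R_{11}-Q|_2^2-|R_{12}-q|_2^2-|Q|_2^2+|q|_2^2\big\rangle .$$

Hence

$$\mathbb E\log Z_{\rm class}\le N\inf_q\Psi(Q,q)+O(\beta^4\sqrt N).\tag{18}$$

Every restricted $\log Z$ is $O(\beta\sqrt N)$-Lipschitz in the standard Gaussian variables. So all the $\log Z_{\rm class}$ are within $N^{4/5}$ of their means, except with probability $e^{-cN^{3/5}/\beta^2}$.

**Second moment.** Let $\mathcal G_\delta$ be the set of regular configurations with $|X_{11}|_2\le\delta$, where $N^{-1/5}\le\delta\le N^{-1/12}$. Its $\nu^{\otimes N}$-measure exceeds $1/2$. Gaussian averaging gives

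$$\mathbb EZ(\mathcal G_\delta)=e^{Np}\int_{\mathcal G_\delta}e^{NJ^2|X_{11}|_2^2/4}\,d\nu^{\otimes N}\ge\tfrac12e^{Np}.$$

Fix $J_1$, larger than the couplings considered, with $J_1\bar\chi$ bounded below one. On a class of pairs with representative $R_{12}=A$, we have

$$|R_{12}|_2^2\le2(A,R_{12})-|A|_2^2+O(\beta^2h^2).$$

By (b), $\int e^{(x,S)}d\nu\le e^{\bar\chi\|x\|^2/2}$. Since $\|R_{11}\|\le\bar\chi+\delta$, integrating $e^{NJ_1^2(A,R_{12})}$ over the second replica gives at most

$$e^{NJ_1^4\bar\chi(\bar\chi+\delta)|A|_2^2/2}\le e^{NJ_1^2|A|_2^2/2}.$$

Summing over the classes, we get

$$\mathbb E\,Z^2\big\langle1_{\mathcal G_\delta\times\mathcal G_\delta}\,e^{N(J_1^2-J^2)|R_{12}|_2^2/2}\big\rangle\le e^{2Np+O(N\delta^2)}.\tag{19}$$

Take $\delta=N^{-1/5}$. The Paley-Zygmund inequality and Gaussian concentration then give, outside an event of probability $e^{-cN^{3/5}/\beta^2}$,

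$$\log Z\ge Np-O(\beta N^{4/5}).\tag{20}$$

**Conclusion.** Now take $\delta=N^{-1/12}$. Since $J^2N\delta^2>N^{0.81}$, Eqs. (15), (18) and (20) show that regular configurations outside $\mathcal G_\delta$ have Gibbs probability at most $e^{-N^{4/5}}$. Equations (19) and (20), with Markov's inequality, give the same bound for pairs in $\mathcal G_\delta$ with $|R_{12}|_2>N^{-1/13}$.

On regular configurations $X_{ab}$ is Lipschitz, up to an error $O(h)$. So $|X_{ab}|_2\le N^{-1/13}$ implies $\sup|X_{ab}|=O(N^{-1/26})$. This proves Eq. (17).

## IV. Fluctuations about the saddle point

We now use the cavity method [19]. A *point* $x=(a,t)$ consists of a replica label and a time.

For functions invariant under relabeling of replicas, $\int_x$ means: integrate over $t$, sum $a$ from $1$ to $n$, and set $n=0$ in the resulting polynomial. This is only notation for the finite sum produced by Gaussian integration by parts. Each replica already present has weight $1$, and one new replica has weight minus their number.

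For a pair $p=(x,y)$ write $S_i(p)=S_i(x)S_i(y)$. Let $\mathbf r(p)$ be $r$ times the indicator that the two labels agree.

**Tame functions.** A *block* is a function of an even number of points that vanishes unless their labels agree, and does not depend on the common label. Call a function *tame* if it is a sum of products of blocks on disjoint arguments, and the sum of the products of their block norms is $\beta^{O(1)}$.

Tame functions are closed under products in separate arguments. They are also closed under contraction of two arguments by $\int_x$. Indeed, a contraction joins two blocks, or shortens one, or gives the factor $n=0$, and Eq. (10) controls the norm. By Eq. (11), all moments of independent replicas of $\nu$ are tame.

Let $\mathbf M(p,p')$ be the covariance of $S(p)$ and $S(p')$ for such replicas. The ladder sum

$$\mathbf D=\sum_{n\ge1}(J^2/2)^{n-1}\mathbf M^n\tag{21}$$

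is tame. To see this, note that $\mathbf M^n$ is the sum of two products of two-point blocks $2^{n-1}r^{*n}\otimes r^{*n}$ and one four-point block $M^n-M_0^n$. By Eq. (4),

$$|M^n-M_0^n|\le\sum_{j=0}^{n-1}M_0^j\,|u_4|\,M_0^{n-1-j}.$$

By Eq. (9), the $n$th term of Eq. (21) therefore has norm at most $n\theta^{2n}\beta^{O(1)}$.

**The recursion.** Fix a finite set $I$ of sites containing site $1$. In $V$, multiply the couplings touching $I$ by $\sqrt u$, and the term $-J^2r$ on $I$ by $u$. At $u=0$ the spins in $I$ are independent with law $\nu$.

Put $Y=X-N^{-1}\sum_{i\in I}S_i(p)$, which does not involve these spins. Integration by parts gives

$$\partial_u\mathbb E\langle f\rangle_u=\frac{J^2}2\int_p\mathbb E\Big\langle f\Big[\sum_{i\in I}S_i(p)Y(p)+\frac1N\sum_{i<j\in I}S_i(p)S_j(p)\Big]\Big\rangle_u .\tag{22}$$

When $\|W\|\le3$, changing $u$ alters the Gibbs density by a factor $e^{O(\beta^2\sqrt N)}$. So Eq. (17) gives $\mathbb E\langle|Y|^m\rangle_u=O(N^{-\alpha m})$, uniformly in $u$. Taylor expansion at $u=0$ is therefore accurate to any power of $N$.

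Its terms are $N^{-l}$ times a tame function contracted with

$$B_m=\mathbb E\langle Y(p_1)\cdots Y(p_m)\rangle_0 .$$

We give such a term the *degree* $2l+m$. Its size is at most $\beta^{O(1)}N^{-\alpha(2l+m)}$.

Symmetry between the sites gives the identity

$$\mathbb E\big\langle(S_1-\mathbf r-X)(p_1)\,X(p_2)\cdots X(p_m)\big\rangle_1=0 .$$

Expand it. The term of degree $m-1$ vanishes, because $\nu$ has covariance $r$. The terms of degree $m$ are

$$-B_m+\frac{J^2}2\mathbf MB_m+\frac1N\sum_{j\ge2}\mathbf M(p_1,p_j)B_{m-2},$$

where $\mathbf M$ acts on the first argument of $B_m$. The inverse of $1-\frac12J^2\mathbf M$ is $1+\frac12J^2\mathbf D$, so

$$B_m=\frac1N\sum_{j\ge2}\mathbf D(p_1,p_j)B_{m-2}+(\text{terms of degree greater than }m).\tag{23}$$

Each substitution of Eq. (23) either lowers $m$ at fixed degree or raises the degree. After finitely many steps, every term contains only $B_0=1$ or is as small as we wish.

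Factors of $W$ can be removed by

$$\mathbb E\langle W_{ij}f\rangle=\frac{1+\delta_{ij}}N\,\mathbb E\langle\partial f/\partial W_{ij}\rangle+\frac JN\int_x\mathbb E\langle S_i(x)S_j(x)f\rangle .$$

We conclude that, for any monomial $f$ in the $S_i(x)$ and $W_{ij}$ with fixed site indices, and for any $d$,

$$\boxed{\mathbb E\langle f\rangle=\sum_{l<d}N^{-l}T_l+O(\beta^{O(1)}N^{-d}),\qquad T_l\text{ tame and independent of }N.}\tag{24}$$

## V. A lower bound on the gap

From now on $\beta=\kappa\log N$, with $\kappa$ a large constant. For a Hermitian operator $A$ put

$$\mathcal V(A)=\langle A(0)A(\beta/2)\rangle-\langle A\rangle^2 .$$

Apply Eq. (24) to $S_1S_2$ at time $0$, multiplied by $S_1S_2$ at time $\beta/2$. The average $\mathbb E\mathcal V(\sigma_1^z\sigma_2^z)$ is the difference between the cases of equal and unequal replica labels.

Products in which no block joins the two times cancel in this difference. In every other product the total $w$ is $\beta$. Taking $d>\kappa\gamma$, we find

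$$\mathbb E\mathcal V(\sigma_1^z\sigma_2^z)\le\beta^{O(1)}e^{-\gamma\beta}.\tag{25}$$

Let $p_k$ be the Gibbs weights of the eigenstates, and $U=\sum_{i<j}W_{ij}\sigma_i^z\sigma_j^z$. Then

$$\mathcal V(U)=\sum_{k,l}\sqrt{p_kp_l}\,|(U-\langle U\rangle)_{kl}|^2\ge\sum_kp_k(U_{kk}-\langle U\rangle)^2 .$$

The derivative $\partial_Jp_0=\beta p_0(U_{00}-\langle U\rangle)$ is $\beta$ times the covariance of $1_{k=0}$ and $U_{kk}$. Cauchy-Schwarz therefore gives

$$\big|\partial_J\sqrt{1-p_0}\big|\le\tfrac12\beta\sqrt{\mathcal V(U)}.\tag{26}$$

At $J=0$ we have $1-p_0\le Ne^{-2\Gamma\beta}$. Also $\mathcal V(U)\le\sum W_{ij}^2\sum\mathcal V(\sigma_i^z\sigma_j^z)$. Integrating Eq. (26) and using Eq. (25) gives $\mathbb E\sqrt{1-p_0}\le N^2e^{-\gamma\beta/2}$. Hence, w.h.p.,

$$\boxed{\zeta(\beta):=\sum_{k\ge1}e^{-\beta\omega_k}\le N^5e^{-\gamma\beta}.}\tag{27}$$

Thus $\omega_1\ge\gamma-5/\kappa$. Since $\gamma<\Delta$ and $\kappa$ are arbitrary, $\omega_1\ge\Delta-o(1)$.

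## VI. The susceptibility matrix

### A. The corrections to the RPA

In this section kernels are $N\times N$ matrices depending on a time difference, and products include convolution. Let $C_{ij}(t)=\langle S_i(0)S_j(t)\rangle$.

Define polynomials by $\sum_ny^nP_n(\lambda)=(1-\lambda y+y^2)^{-1}$. They are orthonormal for the semicircle law. The RPA correlation function and its effective interaction are

$$C^0=(1-rV)^{-1}r=\sum_{n\ge0}J^nr^{n+1}P_n(W),\qquad L=V+VC^0V=\sum_{n\ge1}J^nr^{n-1}P_n(W).\tag{28}$$

By Eq. (9), these series converge in $\|\cdot\|_\gamma$ when $\|W\|$ is close to $2$, which holds w.h.p.

For a matrix kernel $F$, let $\Phi(F)$ be the diagonal matrix with entries

$$\Phi(F)_{ii}(t)=\tfrac12\iint u_4(0,t,s,s')F_{ii}(s-s')\,ds\,ds' .$$

By Eq. (11), $\|\Phi(F)(t)\|\le\beta^{O(1)}\|F\|_0\,e^{-\gamma|t|}$. Define

$$\mathcal A=(1-rV)C(1-Vr)-r(1-Vr),\qquad\tilde L=V+VCV,\qquad\mathcal B=\mathcal A-\Phi(\tilde L-\tilde L\mathcal A\tilde L).\tag{29}$$

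These are polynomials in $C$ and $W$, and they satisfy

$$C=C^0+(1+C^0V)\mathcal A(1+VC^0),\qquad\tilde L=L+L\mathcal AL .$$

### B. Counting powers of $N$

We claim that

$$\mathbb E\operatorname{tr}\mathcal A(t)^4\le\beta^{O(1)}N^{-1}e^{-4\gamma|t|},\qquad\mathbb E\operatorname{tr}\mathcal B(t)^4\le\beta^{O(1)}N^{-3}e^{-4\gamma|t|}.\tag{30}$$

Represent each factor $C_{ij}(s)$ by its own replica. The two points of that replica must form a block, which supplies a factor $e^{-\gamma|s|}$. So Eq. (24) expands both traces in integer powers of $N$, with coefficients bounded by $\beta^{O(1)}e^{-4\gamma|t|}$. It remains to show that the leading coefficients vanish, and this can be done at fixed $\beta$.

**Reduction to perturbation theory.** Replace $V$ everywhere by $\xi JW-\xi^2J^2r$, keeping $r$ and $\nu$ fixed. This replaces the explicit $J^2$ in Eqs. (21) and (22) by $\xi^2J^2$. The coefficients generated in Sec. IV are therefore analytic for $|\xi|<1/\theta$.

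The identities used in Sec. IV also hold for each Taylor coefficient at $\xi=0$. So do the necessary error bounds. Indeed, each derivative in $\xi^2$ inserts $\frac14NJ^2\int_pY(p)^2$ into an average over a product measure. Hence every Taylor coefficient of $B_m$ is $O(N^{-m/2})$.

By analyticity, it suffices to prove the orders $N^{-1}$ and $N^{-3}$ at each fixed order in $\xi$.

**The diagrams.** In the linked cluster expansion [20], the vertices are cumulants of $\nu$, the lines are $V$, and the sites are summed without restriction. Summing the vertices of order two turns the lines into $L$.

Thus $\mathcal A$ is the sum of connected diagrams with lines $L$, vertices of order at least four, and two external legs attached directly to vertices. The diagram with a single line is $\Phi(L)$. Since

$$\tilde L-\tilde L\mathcal A\tilde L=L-2L(\mathcal AL)^2-L(\mathcal AL)^3,$$

$\mathcal B$ is a linear combination of the *other* diagrams.

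At a fixed order in $\xi$, each line is a sum of entries $P_n(W)_{ij}$ with $n\ge1$. The variables $\sqrt NP_n(W)_{ij}$ have bounded moments. They converge jointly to centered Gaussians that are independent for distinct pairs $\{i,j\}$ [21].

A product of $e$ lines therefore has mean $O(N^{-e/2})$. The mean is $o(N^{-e/2})$ unless every pair of sites carries an even number of lines. All the averages below are Laurent polynomials in $N$, so any such gain is a full power of $N$.

Consider a diagram with $e$ lines and with $n$ vertices other than those carrying the legs.

- **Both legs on one vertex.** The diagram is a diagonal matrix $(d_i)$. Since $e\ge2n+1$, we have $\mathbb Ed_i^2=O(N^{2n-e})=O(N^{-1})$. This order requires all vertices to have order four and all free sites in the two copies to be distinct.

  Unless the diagram is $\Phi(L)$, it also requires every bundle of parallel lines in each copy to be even. Halving the bundles would give a graph with one vertex of degree one and all others of degree two, which is impossible. So $\mathbb Ed_i^2=O(N^{-2})$, and $\mathbb E\sum_id_i^4=O(N^{-3})$ by Gaussian hypercontractivity. For $\Phi(L)$ itself the last average is $O(N^{-1})$.

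- **Legs on different vertices.** Now $e\ge2n+3$. The matrix $F$ of the diagram obeys $\mathbb E\operatorname{tr}(FF^T)^2=O(N^{4+4n-2e})=O(N^{-2})$. This order again requires vertices of order four and distinct sites.

  But an odd number of lines then joins a leg vertex to the other vertices of its own copy. Some pair of sites therefore carries an odd number of lines, and the average is $O(N^{-3})$.

Hölder's inequality for traces completes the proof of Eq. (30).

**Norm bounds.** By Eq. (30), w.h.p. $\|\mathcal A\|_\gamma\le N^{-1/4+\varepsilon}$ and $\|\mathcal B\|_\gamma\le N^{-3/4+\varepsilon}$. Here and below $\varepsilon>0$ is arbitrarily small. By Eq. (29),

$$\mathcal A=\Phi(L)+\mathcal B+O(\beta^{O(1)}\|\mathcal A\|_\gamma^2).$$

Moreover, Eq. (28) shows that $\Phi(L)(t)$ is the diagonal part of $f_t(W)$. Here $f_t$ is analytic near $[-2,2]$, has size $\beta^{O(1)}e^{-\gamma|t|}$, and has zero semicircle mean.

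We use eigenvalue rigidity [22]: w.h.p. each $\lambda_k$ is within $N^{-2/3+\varepsilon}\min(k,N+1-k)^{-1/3}$ of its semicircle quantile. It implies $|\operatorname{tr}f_t(W)|\le N^\varepsilon e^{-\gamma|t|}$.

Given the eigenvalues, the eigenvector matrix $O$ is Haar distributed. Concentration on the orthogonal group [23] then gives $|f_t(W)_{ii}|\le N^{-1/2+\varepsilon}e^{-\gamma|t|}$ in every moment. Using the last display twice, we obtain, w.h.p.,

$$\|\mathcal A\|_\gamma\le N^{-1/2+\varepsilon},\qquad\|\mathcal A-\Phi(L)\|_\gamma\le N^{-3/4+\varepsilon}.\tag{31}$$

### C. The ground state

Fix $\gamma'<\gamma$, and transform Eq. (29) with the weight $\cosh zt$, where $|\operatorname{Re}z|\le\gamma'$.

By Sec. V, w.h.p. $\omega_1\ge\gamma$ and $\zeta(b)\le N^5e^{-\gamma b}$ for all $b\ge\beta/2$. The entries of $C(t)$ differ from their ground-state values by at most $2\zeta(\beta-|t|)$. So the transform of $C$ equals $\chi(z)$ up to $O(N^7e^{-(\gamma-\gamma')\beta/2})$.

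Replacing $r_\beta$ by $r_\infty$ costs $O(e^{-c\beta})$, by Eq. (9). So does replacing the transform of a convolution by the product of the transforms, since the error comes only from times whose sum exceeds $\beta/2$ in modulus. For large $\kappa$, all these errors are $O(1/N)$.

The transform of $1-rV$ is $\hat r(\Sigma-JW)$. It has the bounded inverse $\sum_n(J\hat r)^nP_n(W)$, which also defines the resolvent below if $\hat r$ vanishes. Equation (31) now gives, for every $\gamma'<\Delta$ and $\varepsilon>0$, w.h.p.,

$$\boxed{\sup_{|\operatorname{Re}z|\le\gamma'}\big\|\chi(z)-(\Sigma(z)-JW)^{-1}\big\|\le N^{-1/2+\varepsilon}.}\tag{32}$$

Orthonormality of the $P_n$ then gives

$$\boxed{\frac1N\operatorname{tr}\chi(z)\chi(z')\to\frac{\hat r(z)\hat r(z')}{1-J^2\hat r(z)\hat r(z')},\qquad\chi_{SG}\to\frac{\hat r(0)^2}{1-J^2\hat r(0)^2}.}\tag{33}$$

The second limit is Young's formula, and it diverges as $J\uparrow J_c$.

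For real $z<\Delta$, Eq. (32) gives $\|\chi(z)\|\to\hat r/(1-J\hat r)^2$, which diverges as $z\uparrow\Delta$. On the other hand, Eq. (2) gives $\|\chi(z)\|\le\|\chi(0)\|/(1-z^2/\omega_1^2)$. So $\omega_1\le\Delta+o(1)$. Together with Sec. V, this proves

$$\boxed{\omega_1\to\Delta,\qquad\text{where }J\hat r(\Delta)=1.}\tag{34}$$

### D. The largest eigenvalues

Put $\Lambda=\lambda_1-W+N^{-2/3}$ and $\|F\|_\Lambda=\|\Lambda^{-1/2}F\Lambda^{-1/2}\|$. For real $z\in[0,\gamma']$, Eqs. (29) and (31) give

$$\mathcal D(z):=\chi(z)^{-1}-\Sigma(z)+JW=-\hat r(z)^{-2}\!\int\Phi(L)(t)\cosh(zt)\,dt+O(N^{-3/4+\varepsilon}).$$

The error is $O(N^{-1/12+\varepsilon})$ in $\|\cdot\|_\Lambda$.

For the main term, condition on the eigenvalues. Let $d_i=f(W)_{ii}$, with $f=e^{\gamma|t|}f_t$. In the eigenbasis of $W$, this diagonal matrix has entries $F_{kl}=\sum_iO_{ik}O_{il}d_i$. Their means are

$$\delta_{kl}\,\frac{\operatorname{tr}f(W)+2f(\lambda_k)}{N+2}.$$

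The gradient of $F_{kl}$ in $O$ has norm at most

$$2\max|d_i|+2\|f\|_\infty\Big(\sum_iO_{ik}^2O_{il}^2\Big)^{1/2}.$$

The Poincaré inequality on the orthogonal group has constant $O(1/N)$ [23]. Hence the conditional mean of $F_{kl}^2$ is at most $N^{-2+\varepsilon}$.

Rigidity gives $\sum_{k\le m}\Lambda_k^{-1}\le N^{2/3+\varepsilon}m^{1/3}$. Take $m=N^{2/5}$.

- The part of $\Lambda^{-1/2}F\Lambda^{-1/2}$ with $k\le m$ or $l\le m$ has Hilbert-Schmidt norm $N^{-1/10+\varepsilon}$.
- On the rest, $\Lambda\ge cN^{-2/5}$ and $\|F\|\le N^{-1/2+\varepsilon}$, which gives the same bound.

Integrating over $t$, we find that, w.h.p.,

$$\sup_{0\le z\le\gamma'}\|\mathcal D(z)\|_\Lambda\le N^{-1/13}.\tag{35}$$

This says that $\pm\mathcal D\le N^{-1/13}\Lambda$. By the min-max principle, for fixed $k$ the $k$th smallest eigenvalue of $\chi^{-1}$ is $\Sigma-J\lambda_k+o(N^{-2/3})$. Thus, for $0\le z<\Delta$,

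$$\boxed{k\text{th largest eigenvalue of }\chi(z)=\frac1{\Sigma(z)-J\lambda_k}+o(N^{-2/3}).}\tag{36}$$

## VII. The lowest levels in a strong field

To locate the levels themselves, we must continue Eq. (35) beyond $\Delta$. We must also exclude low states to which the operators $\sigma_i^z$ do not couple. Both follow from one inequality.

Let $\tilde H=\mathcal H-E_0$, where $E_0$ is the ground-state energy. We shall show that, for $J\le\Gamma/40$, w.h.p.

$$\langle\psi|\tilde H|\psi\rangle\ge2.1\,\Gamma\,\|\psi\|^2\quad\text{whenever }\psi\perp\Omega\text{ and }\psi\perp\sigma_i^z\Omega\text{ for all }i.\tag{37}$$

### A. States orthogonal to the single-spin excitations

Write $\psi=f\Omega$, and let $\pi=\Omega^2$ be the law of the spins $\sigma=S(0)$. The energy of $\psi$ is

$$\mathcal E_\pi(f)=\Gamma\sum\sqrt{\pi(\sigma)\pi(\sigma')}\,\big(f(\sigma)-f(\sigma')\big)^2,$$

where the sum is over the edges of the hypercube.

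We work at finite $\beta$ with discrete time, and remove both cutoffs at the end. As in Refs. [8, 24], we decouple the positive matrix $J(W+\|W\|)$ by a Hubbard-Stratonovich field $\varphi$. Given $\varphi$, the paths are independent. So $\pi$ is an average of product measures $\pi_\varphi$, and Cauchy-Schwarz gives $\mathcal E_\pi\ge\mathbb E_\varphi\mathcal E_{\pi_\varphi}$.

Let $m_i$ and $v_i^2=1-m_i^2$ be the mean and variance of $\sigma_i$ under $\pi_\varphi$. Let $f_A$ be the coefficients of $f$ in the orthonormal basis $\prod_{i\in A}(\sigma_i-m_i)/v_i$. Then

$$\mathcal E_{\pi_\varphi}(f)=\sum_Af_A^2\sum_{i\in A}\frac{2\Gamma}{v_i}.$$

Since $2/v\ge4-3v^2$ for $0<v\le1$, we obtain

$$\mathcal E_\pi(f)\ge\Gamma\,\mathbb E_\varphi\Big[4\operatorname{Var}_\varphi f-3\sum_i\operatorname{Cov}_\varphi(f,\sigma_i)^2\Big].\tag{38}$$

By (b), each conditional path has covariance at most $1/\Gamma$ in operator norm, up to a vanishing discretization error. The Brascamp-Lieb inequality [25] therefore gives

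$$\operatorname{Var}F(\varphi)\le x\,\Gamma\,\mathbb E_\varphi\|\nabla F\|^2,\qquad x=\frac{2J\|W\|}{\Gamma-2J\|W\|}+o(1).$$

For $J\le\Gamma/40$ we have $x\le0.115$ w.h.p. We apply the inequality three times.

- For $F=\langle f\rangle_\varphi$, the gradient is $\operatorname{Cov}_\varphi(f,S_j(t))$, with squared norm at most $\operatorname{Var}_\varphi f/\Gamma$. Hence $\operatorname{Var}\langle f\rangle_\varphi\le x\operatorname{Var}_\pi f$.
- The same bound for linear functions shows that $\mathbb E_\varphi\operatorname{Cov}_\varphi(f,\sigma)$ is within $x(\operatorname{Var}_\pi f)^{1/2}$ of $\operatorname{Cov}_\pi(f,\sigma)$ in Euclidean norm.
- For $F_i=\operatorname{Cov}_\varphi(f,\sigma_i)$, put $a_j(t)=\operatorname{Cov}_\varphi(\sigma_j,S_j(t))/v_j$, so that $\int a_j^2\le1/\Gamma$. The derivative of $F_i$ in $\varphi_j(t)$ is $f_{\{i,j\}}v_ia_j(t)$ for $j\ne i$, and $-2m_if_{\{i\}}a_i(t)$ for $j=i$. Hence $\sum_i\operatorname{Var}F_i\le4x\operatorname{Var}_\pi f$.

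Inserting these in Eq. (38) gives

$$\mathcal E_\pi(f)\ge4\Gamma(1-4x)\operatorname{Var}_\pi f-3\Gamma\big(\|\operatorname{Cov}_\pi(f,\sigma)\|+x\sqrt{\operatorname{Var}_\pi f}\big)^2 .$$

This inequality is continuous in $\pi$, so the cutoffs can be removed. For $\psi$ as in Eq. (37) the covariance vanishes, and $4-16x-3x^2>2.1$. This proves Eq. (37).

### B. Continuation to the band edge

On the orthogonal complement of $\Omega$ we can write

$$\chi(z)=B^*(\tilde H^2-z^2)^{-1}B,\qquad Be_i=(2\tilde H)^{1/2}\sigma_i^z\Omega .$$

The double commutator of $\mathcal H$ with $\sigma_i^z$ and $\sigma_j^z$ gives $B^*B=4\Gamma\operatorname{diag}\langle\sigma_i^x\rangle$. This matrix is positive and at most $4\Gamma$.

If $\psi$ is orthogonal to $\Omega$ and to the range of $B$, then Eq. (37) applies to $\tilde H^{1/2}\psi$. Thus $\langle\psi|\tilde H^2|\psi\rangle\ge2.1\Gamma\omega_1\|\psi\|^2$. The Schur complement formula now gives

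$$\chi(z)^{-1}=\chi(0)^{-1}-z^2\Big[(B^*B)^{-1}+\sum_n\frac{y_ny_n^T}{\mu_n-z^2}\Big],\qquad\mu_n\ge2.1\,\Gamma\omega_1,\tag{39}$$

for some real vectors $y_n$. It also shows that, for $z^2<2.1\Gamma\omega_1$, the number of excitation energies below $z$ equals the number of negative eigenvalues of $\chi(z)^{-1}$.

Since $\omega_1\to\Delta<2\Gamma$, we can fix $z_1$ with $\Delta<z_1<(2.1\Gamma\Delta)^{1/2}$. On the disc $|z|\le z_1$, the norm of the bracket in Eq. (39) is at most a constant times its norm at $z=\Delta/2$. The latter is bounded, by Eq. (32). So w.h.p. $\chi^{-1}$ is analytic and uniformly bounded on this disc.

Vitali's theorem, applied to $N^{-1}\operatorname{tr}\chi^{-1}$, shows that $\Sigma$ extends analytically to the interior of the disc. We have $\Sigma(\Delta)=2J$, and Eq. (39) gives $\Sigma'(\Delta)\le-\Delta/(2\Gamma)$.

On a slightly smaller disc, $\log\|\mathcal D(z)\|_\Lambda$ is subharmonic and at most $\frac23\log N+O(1)$. On the segment $[0,\gamma']$ it is at most $-\frac1{13}\log N$, by Eq. (35). The harmonic measure of this segment, seen from $z$, tends to one as $\gamma'\uparrow\Delta$ and $z\to\Delta$. Hence $\|\mathcal D(z)\|_\Lambda\le N^{-1/14}$ on a fixed interval around $\Delta$.

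On that interval, the $k$th smallest eigenvalue of $\chi(z)^{-1}$ is $\Sigma(z)-J\lambda_k+o(N^{-2/3})$, uniformly in $z$. It is strictly decreasing in $z$ and changes sign at $z=\omega_k$. Therefore, for $0<J\le\Gamma/40$ and each fixed $k$,

$$\boxed{\omega_k=\Delta+\frac{J}{|\Sigma'(\Delta)|}\,(2-\lambda_k)+o(N^{-2/3}).}\tag{40}$$

In particular, $N^{2/3}(\Delta-\omega_1)|\Sigma'(\Delta)|/J$ converges in distribution to the GOE Tracy-Widom law [26]. Any fixed number of the lowest levels have, in the same scaling, the joint limit law of the top GOE eigenvalues.

## VIII. Conclusions

For all $J<J_c$, we have shown that the ground-state susceptibility matrix is a resolvent of the coupling matrix, Eq. (32). Young's formula, Eq. (33), is its mean square. The gap is self-averaging, with the value in Eq. (34), and the largest susceptibilities follow the top eigenvalues of $W$, Eq. (36). In a strong field the lowest energy levels do so too, Eq. (40).

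Equation (40) is proved only for $J\le\Gamma/40$. That restriction enters only through Eq. (37), where any constant larger than $\Delta$ would suffice, and we have not proved such a bound in the rest of the phase. Our limits concern typical samples, and do not control disorder averages dominated by rare ones. We have not treated $J\ge J_c$ or a longitudinal field.
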